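# Poincaré series and the wandering domain problem for attracting skew products

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a polynomial skew product of $\mathbb C^2$, monic in the fibre variable, has no wandering Fatou component over an attracting basin of the base. Nothing is assumed about the multiplier, the number of critical points, or their orbits.

## Introduction and main statement

Makienko [Mak] studies a rational map $R$ through the series $\sum x^n/(R^n)'(a)$ and a companion series of Cauchy kernels, evaluated at the critical points. Summability takes the place of hyperbolicity, and the weight $x$ is an auxiliary parameter. A series of the first kind also arises in a problem in two variables in which the weight is supplied by the dynamics.

**Definition.** An *attracting skew product* is a holomorphic map
$$F(z,w)=(p(z),f_z(w))$$
of $D\times\overline{\mathbb C}$ to itself. Here $D$ is a disc about $0$, $p$ is nonconstant with $p(0)=0$ and $|p'(0)|<1$, and the $f_z$ are rational maps of degree $d\ge2$. We write $f=f_0$ and let $J$ be the Julia set of $f$. A Fatou component of $F$ is *bulging* if it contains $\{0\}\times V$ for some Fatou component $V$ of $f$.

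**Theorem A.** *Let $F$ be an attracting skew product with $J\ne\overline{\mathbb C}$. Every Fatou component of $F$ is mapped by some iterate into a periodic bulging component. In particular, $F$ has no wandering Fatou component.*

Sullivan's theorem [Sul] fails for polynomial skew products with a parabolic base [ABDPR]. Lilov [Lil] proved it for a superattracting base. When $0<|p'(0)|<1$, individual fibres can contain wandering discs [PV]. The absence of wandering components was established in the following cases:

1. under a subhyperbolicity assumption on $f$ [PS];
2. when $|p'(0)|$ is small in terms of $f$ [Ji1];
3. under non-uniform hyperbolicity assumptions on $f$ [Ji2];
4. for unicritical fibre maps $w^d+c(z)$, by Ji and Shen [JS].

The last result is the closest to ours. To our knowledge the general polynomial case was open.

**Corollary A.** *Let $F(z,w)=(p(z),q(z,w))$ be a polynomial map with $p$ nonconstant and $q$ monic of degree at least two in $w$. No Fatou component that meets a fibre over the basin of a finite attracting cycle of $p$ is wandering.*

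The perturbation of $f$ at time $n$ has size $O(\lambda^n)$ for some $\lambda<1$. Compensating it at time zero costs about $\lambda^n$ divided by the vertical derivative of $F^n$. These are the terms of Makienko's series at $x=\lambda$. Theorem 9 shows that the required summability, which is a hypothesis in [Mak], here holds automatically. Its proof uses the Cauchy kernels at the critical points. We pull these back along the orbit, whereas [Mak] pushes them forward by the Ruelle operator. The reduction to a bound on vertical derivatives also underlies [Ji2] and [JS]. Unlike [JS], we need no transversality of the critical curves.

The same estimates give a result in one variable.

**Theorem B.** *Let $f$ be a rational map of degree at least two with $\infty\notin J$. For Lebesgue almost every $w\in J$, the series $\sum x^n/(f^n)'(w)$ converges for all $|x|<1$. If $f$ is a polynomial, almost every point of $J$ has Lyapunov exponent zero.*

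For unicritical polynomials this is due to Levin, Przytycki and Shen [LPS].

## Proof of Theorem A

Our aim is to show that an open set of orbits staying near $J$ cannot be contracted exponentially. Such a contraction will produce a disc about a critical point in $J$ that an iterate of $f$ maps into itself.

We may shrink $D$. By the theorems of Koenigs and Böttcher we assume that $p$ is linear or a power of $z$. A substitution $z=u^s$ preserves these forms and makes the critical points of $f_z$ holomorphic functions of the base variable. Let $\mathcal C$ be the list, with multiplicity, of those functions $c(z)$ for which $c(0)\in J$. Put $M=\#\mathcal C$ and $\ell=M+1$.

Place $\infty$ in the Fatou set of $f$ and put $K_t=\{w:\operatorname{dist}(w,J)\le t\}$. After rescaling $w$ and shrinking $D$, we may assume the following.

1. The radius of $D$ is less than $1$, and $|p'|\le\lambda<1$ on $D$.
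2. The set $K_3$ contains no attracting periodic point of $f$.
3. Near $\overline D\times K_3$ the function $f_z(w)$ is holomorphic, and $f_z'(w)=h(z,w)\prod_{c\in\mathcal C}(w-c(z))$ with $h$ free of zeros.

Let $\Lambda\ge2$ bound the first partial derivatives of $f_z(w)$ on $\overline D\times K_3$. For nearby points of $D\times K_2$, the map $F$ multiplies distances in the maximum norm by at most $2\Lambda$. The letter $C$ denotes constants that may change from line to line. For a disc or bidisc $\Delta$, we write $t\Delta$ for its concentric dilate.

### Poincaré series of an orbit

Write $F^k(z,w)=(z_k,w_k)$, so that $|z_k|\le\lambda^k$. Put
$$a_k=-\log|\partial_w w_k|,\qquad \delta_k=\min\Bigl(1,\min_{c\in\mathcal C}|w_k-c(z_k)|\Bigr),\qquad \tau_k=-\log\delta_k,\qquad b_k=a_k-\tau_k .$$
Thus $e^{-b_k}$ is the largest modulus among the vertical pullbacks of $dw$ and of the Cauchy kernels $dw/(w-c)$. We call $\sum e^{-b_k}$ the Poincaré series of the orbit. For an orbit in $K_1$ that avoids the critical points, the factorization of $f_z'$ gives
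$$a_{k+1}\le a_k+M\tau_k+C=b_k+\ell\tau_k+C.\tag{1}$$

The first lemma is a version of an observation of Przytycki [Prz1].

**Lemma 1.** *Let $T$ be large. Among $l$ consecutive times at which $w_k\in K_1$ and $|z_k|\le e^{-T}$, at most $C(1+l/T)$ satisfy $\tau_k\ge T$.*

*Proof.* Suppose two such times differ by $s$ and have the same nearest $c\in\mathcal C$. Write $c=c(0)$. Comparing the orbit with the $f$-orbit of $c$ gives $|f^s(c)-c|\le R:=C(2\Lambda)^se^{-T}$, provided $R$ is small. Since $f'(c)=0$,
$$f^s(B(c,2R))\subset B(c,R+C\Lambda^sR^2).$$
If $s/T$ is less than a small constant, $B(c,2R)$ is therefore mapped into itself. This contradicts $c\in J$. ∎

**Lemma 2.** *There is $c_0\in(0,1)$ with the following properties. Let $w_i,\dots,w_j\in K_1$, and let the orbit avoid the critical points before time $j$.*

(a) *If $re^{a_i}\sum_{i\le k<j}e^{-b_k}\le c_0$, then for $i\le k\le j$ the fibre map from time $i$ to time $k$ has derivative at most $2e^{a_i-a_k}$ on $B(w_i,r)$.*

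(b) *If $1\le R\le1/\delta_i$ and $R^\ell e^{b_i}\sum_{i<k<j}e^{-b_k}\le c_0$, then for $i<k\le j$ this map takes $B(w_i,R\delta_i)$ into the disc about $w_k$ of radius*
$$CR^\ell e^{b_i-a_k}.$$
*When $\delta_k>0$, this radius equals $CR^\ell e^{b_i-b_k}\delta_k$.*

*Proof.* On $B(w_k,\delta_k/2)$ we have $|f_{z_k}''/f_{z_k}'|\le C/\delta_k$. As long as the bound in (a) holds, the image at time $k$ lies within $r_k=2re^{a_i-a_k}$ of $w_k$. Since $\sum r_k/\delta_k\le2c_0$, the logarithm of the distortion is at most $2Cc_0$, which is less than $\log2$ for small $c_0$. This proves (a) by induction.

For (b), the factorization gives $|f'_{z_i}|\le CR^M|f'_{z_i}(w_i)|$ on $B(w_i,R\delta_i)$. So the first image has radius at most $CR^\ell e^{b_i-a_{i+1}}$. Decrease $c_0$ and apply (a) from time $i+1$. ∎

Next we bound the Poincaré series by integration, without using any expansion.

**Lemma 3.** *Let $N$ be large, let $m\le N$, and let $\Delta$ be a bidisc of radius $r\le1$ with $4\Delta\subset D\times\mathbb C$. Suppose that $w_k(4\Delta)\subset K_1$ and $\sup_\Delta|\partial_ww_k|\ge e^{-N}$ for all $k<m$. Then $\Delta$ contains a bidisc $\Delta'$ of radius $r'=(r/N)^5$ on which, for all $k<m$ and $c\in\mathcal C$:*

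1. *the functions $a_k$ and $\log|w_k-c(z_k)|$ are finite and oscillate by at most $1$;*
2. *$b_k\ge\log r'$.*

*Proof.* Consider the functions $r\,\partial_ww_k$ and $w_k-c(z_k)$. There are at most $CN$ of them. Divide them by a constant so that they are bounded by $1$ on $\frac72\Delta$, and rescale $\Delta$ to radius one. By Cauchy's inequality, each resulting function $u$ has $\sup_{2\Delta}|u|\ge re^{-N}/C$. The standard $L^1$ bound for negative plurisubharmonic functions gives
$$\int_{3\Delta}v\le A:=CN^2/r,\qquad\text{where } v=-\sum_u\log|u|.$$
By the Poincaré–Lelong formula, the zero sets have total area at most $CA$ in $2\Delta$.

Place about $\rho^{-4}$ disjoint balls of radius $2\rho$ in $\Delta$. By Lelong's lower bound for area, at most $CA\rho^{-2}$ of the concentric balls of radius $\rho$ meet a zero set. Take $\rho$ to be a small constant divided by $A$. By Markov's inequality, one of the balls of radius $\rho$ is free of zeros and has mean value of $v$ at most $CA$.

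On that ball each $-\log|u|$ is nonnegative and harmonic. Harnack's inequality gives $|\nabla\log|u||\le CA^2$ on the half ball. In the original coordinates the half ball has radius at least $r^2/(CN^2)$, and the gradients are at most $CN^4/r^3$. This gives (1). The same gradient bound and $|\partial_ww_k|\le C/r$ give (2). ∎

### Gates and returns

The arguments by contradiction below involve sequences of orbits. We fix a free ultrafilter and take all limits, including those in $o(\cdot)$ and $O(\cdot)$, along it. A *time* is then a sequence of integers, and a *constant* does not depend on the index of the sequence. An estimate valid for every time in a given range is uniform on that range, because we can apply it to the worst time. Given a scale $S\to\infty$, we write $[u]=\lim u/S$.

**Definition.** A time $i<j$ is a *gate* for $j$ if
$$g(i,j):=\bigl[\min(b_{i+1},\dots,b_{j-1},a_j)-b_i\bigr]>0 .$$

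By (1), a gate satisfies $g(i,j)\le\ell[\tau_i]$. In particular $[\tau_i]>0$.

**Lemma 4.** *Let $m=O(S)$ and $w_0,\dots,w_m\in K_1$. Suppose that $a_k=O(S)$ for $k\le m$, that $[a_m]>0$, and that $b_k\ge-o(S)$ for $k<m$. Assume also:*

(i) *for each $\alpha>0$, the number of $k<m$ with $\tau_k\ge\alpha S$ is bounded;*

(ii) *if $j\le m$ and $0<\alpha<[a_j]$, then $j$ has a gate $i$ with $[b_i]<\alpha$.*

*Then there are times $i<j<m$, a function $c\in\mathcal C$ and a constant $\gamma>0$ with the following properties.*

1. *$\delta_i=|w_i-c(z_i)|$ and $\delta_j=|w_j-c(z_j)|$, and both are at most $e^{-\gamma S}$.*
2. *The disc $B(c(z_i),\delta_i)$ is carried into $B(w_k,e^{-\gamma S})$ at each time $k\in[i,j]$, and into $B(c(z_j),\delta_i^3)$ at time $j$.*

*Property 2, with the same number $\delta_i$, also holds for all orbits in $K_1$ whose values of $a_k$ and $\log|w_k-c'(z_k)|$, for $k<m$ and $c'\in\mathcal C$, differ from those of the given orbit by at most $1$.*

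*Proof.* We first find times $i_1>i_2>\cdots$ such that $i_{s+1}$ is a gate for $i_s$ and $[b_{i_{s+1}}]\le[b_{i_s}]$.

Suppose that some $j$ with $[a_j]>0$ has no gate with $[b_i]=0$. By (ii) it has gates $i_s$ with $[b_{i_s}]$ strictly decreasing. By the definition of a gate, these times decrease and each is a gate for the preceding one.

Otherwise, every $j$ with $[a_j]>0$ has a gate with $[b_i]=0$. Such a gate has $[a_i]=[\tau_i]>0$. So we can start from $m$ and repeat the choice indefinitely.

Let $g_s=g(i_{s+1},i_s)$ and $0<\theta<g_s/(2\ell)$. Lemma 2(b) applies between $i_{s+1}$ and $i_s$ with $R=e^{\theta S}$, since the sum has only $O(S)$ terms. It gives
$$B\bigl(w_{i_{s+1}},e^{\theta S}\delta_{i_{s+1}}\bigr)\longrightarrow B\bigl(w_{i_s},e^{2\ell\theta S}\delta_{i_s}\bigr),\tag{2}$$
and the intermediate images have radii at most $e^{-g_sS/3}$.

By (i), $[\tau_{i_s}]\to0$ as $s\to\infty$. Choose $s<t$ such that $j=i_s$ and $i=i_t$ have the same nearest $c\in\mathcal C$ and $5[\tau_i]<[\tau_j]$. Take $\theta>0$ so small that $(2\ell)^{t-s}\theta$ is less than $[\tau_i]$ and less than each of $g_s,\dots,g_{t-1}$. Composing the inclusions (2) proves both properties. Bounded changes in the logarithmic quantities do not affect any of these estimates, which gives the last assertion. ∎

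To verify (ii) we use the dominant terms of the tails of the Poincaré series, with an exponential weight. Fix $j$ and $\kappa\ge0$, and put
$$\beta_k=b_k-\kappa k\quad(k<j),\qquad\beta_j=a_j-\kappa j,\qquad\sigma_i=\min_{i<k\le j}\beta_k-\beta_i .$$
Call $i<j$ a *record* if $\sigma_i\ge0$, and call $\sigma_i$ its *jump*. Telescoping gives
$$\sum_{\text{records }i<k}\sigma_i=\min_{k\le l\le j}\beta_l-\min_{0\le l\le j}\beta_l.\tag{3}$$
Since $\beta_0\le0$, we obtain:
$$\text{if }\beta_j\ge L>0,\text{ the records with }\beta_i<L\text{ have total jump at least }L.\tag{4}$$
If $\kappa j=o(S)$, a record with $[\sigma_i]>0$ is a gate for $j$.

### The invariant fibre

The next lemma is in the spirit of the derivative estimates of [LPS], but it allows several critical points.

**Lemma 5.** *There is a constant $C_0$, and for each $\kappa>0$ a constant $C_\kappa$, with the following property. Let $w_0,\dots,w_j\in K_1$ be an orbit of $f$ that avoids the critical points before time $j$. For every $T\ge0$, the records with $\tau_i\le T$ have total jump at most $C_0T+\kappa j+C_\kappa$.*

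*Proof.* At a record $i$ we have
$$b_k\ge b_i+\sigma_i+\kappa(k-i)\quad(i<k<j),\qquad \sigma_i\le\ell\tau_i+C.\tag{5}$$
Choose $\sigma_*$ large in terms of $\kappa$, and then $T_*$ large in terms of both. We split the records into three classes.

*Records with $\tau_i\le T_*$.* By (5), Lemma 2(a) applies with a radius $r$ depending only on $\kappa$ and $T_*$. At a later record $k$, the derivative on $B(w_i,r)$ is at most $2e^{T_*-\kappa(k-i)}$. If this class had more than some number $C_\kappa$ of members, two of them would be far apart in time and satisfy $|w_i-w_k|<r/4$. This would give an attracting periodic point in $K_2$. So the class has boundedly many members, each with bounded jump.

*Records with $\tau_i>T_*$ and $\sigma_i\le\sigma_*$.* By Lemma 1 their total jump is at most $C\sigma_*(1+j/T_*)\le\kappa j+C_\kappa$.

*Records with $\tau_i>T_*$ and $\sigma_i>\sigma_*$.* Let $c$ be the critical point nearest to $w_i$. By (5), Lemma 2(b) applies with $R=2e^{\sigma_i/(2\ell)}$. It shows that $B(c,e^{\sigma_i/(2\ell)}\delta_i)$ is carried into $B(w_k,\delta_k)$ for $i<k<j$.

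Let $k$ be a later record of this class with the same nearest point $c$. The image then lies in $B(c,2\delta_k)$. Since $c\in J$, the initial disc is not mapped into itself, so $2\delta_k>e^{\sigma_i/(2\ell)}\delta_i$. Hence
$$\sigma_i\le4\ell(\tau_i-\tau_k).$$
Sum this over consecutive records of the class that belong to $c$ and have $\tau_i\le T$, and use (5) for the last one. Their total jump is at most $5\ell T+C$. Summing over $c$ proves the lemma. ∎

**Proposition 6.** *For every $\varepsilon>0$ there is $\eta>0$ such that the following holds for all large $n$. If $m\le n$, if $B$ is a disc of radius at least $e^{-\eta n}$, and if $f^k(4B)\subset K_1$ for $0\le k\le m$, then $\sup_B|(f^m)'|\ge e^{-\varepsilon n}$.*

*Proof.* Otherwise, for some $\varepsilon\le1$, there are counterexamples with $n\to\infty$ and radius $e^{-o(n)}$. We may shrink the radius by a factor $n$ and take $m$ minimal.

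Apply Lemma 3 to the product map $(p,f)$. It gives an orbit of $f$ with $b_k\ge-o(n)$ for $k<m$ and $a_m\ge\varepsilon n$. Replace $m$ by the first time at which $a_m\ge\varepsilon n$ along this orbit. By (1), all $a_k$ are then $O(n)$.

We check the hypotheses of Lemma 4 with $S=n$. Condition (i) follows from Lemma 1. For (ii), let $0<\alpha<[a_j]$, and let $\kappa\to0$ so slowly that $C_\kappa=o(n)$. By (4), the records with $\beta_i<\alpha n/2$ have total jump at least $\alpha n/2$. By Lemma 5, those with $\tau_i\le\alpha n/(4C_0)$ contribute at most $\alpha n/4+o(n)$. By (i), the others are bounded in number. One of them therefore has $[\sigma_i]>0$, and it is the required gate.

Lemma 4 now gives a disc about a point of $J$ that an iterate of $f$ maps into itself. This is impossible. ∎

We call a uniformly bounded holomorphic function $\varphi$ on the unit disc *thin* if $\sup_{|t|\le1/2}|\varphi'(t)|\le e^{-\gamma n}$ for some constant $\gamma>0$. By the three circles theorem, replacing $1/2$ by $3/4$ gives the same notion.

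**Corollary 7.** *Let $n\to\infty$ and $\gamma n\le i\le j\le n$, where $\gamma>0$ is constant. Let $\psi$ be a holomorphic map of the unit disc into $\{|z|\le\lambda^i\}\times\mathbb C$, and let $\varphi_k$ be the second coordinate of $F^{k-i}\circ\psi$. Suppose that $\varphi_i,\dots,\varphi_j$ take values in $K_{1/2}$. If $\varphi_j$ is thin, then so is $\varphi_i$.*

*Proof.* By cutting $[i,j]$ into boundedly many intervals, we may assume that $(2\Lambda)^{j-i}\lambda^i$ is exponentially small in $n$.

Suppose $\varphi_i$ is not thin. Then $|\varphi_i'|=e^{-o(n)}$ at some point of $\{|t|\le1/2\}$. Since $\varphi_i$ is bounded, it has an inverse branch $\chi$ on a disc $4B$ of radius $e^{-o(n)}$, with values in $\{|t|\le3/4\}$. On $4B$,
$$|\varphi_k\circ\chi-f^{k-i}|\le(2\Lambda)^{k-i}\lambda^i .$$
Hence $f^{k-i}(4B)\subset K_1$, and $f^{j-i}(4B)$ has exponentially small diameter. By Cauchy's inequality, $(f^{j-i})'$ is exponentially small on $B$. This contradicts Proposition 6. ∎

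### Summability

A return as in Lemma 4 can occur in a single fibre without contradiction. The next lemma lets us transfer a return that occurs over a disc of fibres to the fibre $z=0$.

**Lemma 8.** *For every $\varepsilon>0$ there is $\eta\in(0,\varepsilon/2]$ such that the following holds for all large $n$. Let $c\in\mathcal C$, $|\omega|\le1$ and $m\le n$, and let $\xi_k(\zeta)$ be the second coordinate of $F^k(\zeta,c(\zeta)+\omega)$. Suppose that $r>0$, that $|\zeta_0|+r\le e^{-\varepsilon n}$, and that for all $k\le m$*
$$y_k:=\xi_k(\zeta_0)\in K_1,\qquad|\xi_k-y_k|\le e^{-\varepsilon n}\ \text{ on }B(\zeta_0,r).$$
*Then $|\xi_k-y_k|\le e^{-\varepsilon n/2}$ on $B(\zeta_0,e^{\eta n}r)$ for all $k\le m$.*

*Proof.* Let $R\le e^{-\varepsilon n/2}$ be the largest radius such that $|\xi_k-y_k|\le e^{-\varepsilon n/2}$ on $B(\zeta_0,R)$ for all $k\le m$. We approximate the $\xi_k$ on this disc by polynomials of bounded degree.

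Put $l=\lfloor\varepsilon n/(8\log(2\Lambda))\rfloor$. For $s\le l$ and $k+s\le m$, let $G(\zeta,w)$ be the second coordinate of $F^s(p^k(\zeta),w)$. On the bidisc of radius $e^{-\varepsilon n/4}$ about $(\zeta_0,y_k)$, the function $G$ is holomorphic, is $(2\Lambda)^s$-Lipschitz, and satisfies $|G-y_{k+s}|\le1$. For fixed $Q$ and large $n$, its Taylor polynomial of degree $Q$ therefore approximates it within $e^{-Q\varepsilon n/4}$ on the bidisc of radius $2e^{-\varepsilon n/2}$. The same holds for $\xi_0$.

Fix $Q$ with $Q\varepsilon/4>\log(2\Lambda)+2\varepsilon$. Each $\xi_k$ is obtained from $\xi_0$ by composing at most $n/l+1$ maps $G$, and this number is bounded. Compose their Taylor polynomials instead. The accumulated error is at most
$$(n/l+2)(2\Lambda)^ne^{-Q\varepsilon n/4}\le e^{-\varepsilon n},$$
so the approximations stay in the bidiscs where the estimates are valid. We obtain polynomials $P_k$, of degree at most a constant $Q_1$, with $|\xi_k-P_k|\le e^{-\varepsilon n}$ on $B(\zeta_0,R)$.

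On $B(\zeta_0,r)$ we have $|P_k-y_k|\le2e^{-\varepsilon n}$. Bernstein's growth inequality for polynomials gives
$$|\xi_k-y_k|\le3e^{-\varepsilon n}(R/r)^{Q_1}\quad\text{on }B(\zeta_0,R).$$
By the maximality of $R$, either $R=e^{-\varepsilon n/2}$ or $3(R/r)^{Q_1}\ge e^{\varepsilon n/2}$. In both cases $R\ge e^{\eta n}r$ with $\eta=\varepsilon/(4Q_1)$. ∎

**Theorem 9.** *Let $\varepsilon>0$ and let $N$ be large in terms of $\varepsilon$. If $\Delta$ is a bidisc of radius $N^{-2}$ with $4\Delta\subset D\times\mathbb C$, and $w_k(4\Delta)\subset K_{1/4}$ for $0\le k\le N$, then*
$$\sup_\Delta|\partial_ww_N|\ge e^{-\varepsilon N}.$$

*Proof.* Suppose this fails for some $\varepsilon\le1$ along a sequence $N\to\infty$.

*Step 1. Choice of scale.* Let $m\le N$ be the first time with $\sup_\Delta|\partial_ww_m|<e^{-\varepsilon N}$. Lemma 3 gives a bidisc $\Delta'$ of radius $r'=N^{-15}$. We follow the orbit of its centre $(z_0,w_0)$.

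Let $n\in[1,m]$ maximize $a_k/\sqrt k$, and put $S=a_n$. Since $a_m\ge\varepsilon N$,
$$S\ge\varepsilon\sqrt{nN}\ge\varepsilon n,\qquad a_k\le S\sqrt{k/n}\quad(k\le n),\qquad b_k\ge-15\log N=-o(S)\quad(k<n).\tag{6}$$

We claim that $\log N=o(n)$. Put $A_k=a_k+15\log N$, so that $A_k\ge\tau_k$ for $k<n$. By (1), we always have $A_{k+1}\le\ell A_k+C$, and we have $A_{k+1}\le A_k+C_T$ when $\tau_k\le T$. For fixed large $T$, Lemma 1 shows that at most $C_T+Cn/T$ times $k<n$ have $\tau_k>T$. Therefore
$$\varepsilon\sqrt N\le A_n\le\ell^{\,C_T+Cn/T}(15\log N+C_Tn).$$
If $n=O(\log N)$, this fails once $T$ is large. The claim follows. In particular $n\to\infty$ and $r'=e^{-o(n)}$.

*Step 2. A return over a disc of fibres.* We apply Lemma 4 to the orbit up to time $n$. If $\tau_k\ge\alpha S$, then (6) gives $k\ge\alpha^2n/2$. Lemma 1, with $T$ a small multiple of $n$, then gives (i).

For (ii), let $0<\alpha<[a_j]$ and use records with $\kappa=0$. Put $k_*=\lfloor\alpha^2n/16\rfloor$. By (6), $k_*<j$. By (3) and (6), the records before $k_*$ have total jump at most $\alpha S/4+o(S)$. So by (4), the records with
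$$i\ge k_*,\qquad b_i<\alpha S/2\tag{7}$$
have total jump at least $\alpha S/4-o(S)$.

Let $i$ be one of these records and put $r=c_0\delta_i/n$. Lemma 2(a) applies to $B(w_i,r)$ up to time $j$. The images have radii at most $2/n$, and the image at time $j$ has radius at most $e^{b_i-a_j}\le e^{-\alpha S/2}$. By Corollary 7, applied to $\psi(t)=(z_i,w_i+rt)$, the number $\delta_i$ is exponentially small in $n$. By Lemma 1, there are only boundedly many records satisfying (7). One of them has $[\sigma_i]>0$, which proves (ii).

Let $i,j,c,\gamma$ now be given by Lemma 4. By Lemma 3, the inclusions of Lemma 4 hold for every orbit starting in $\Delta'$. By (6), $i/n$ is bounded below.

*Step 3. Passing to $z=0$.* Put $\varphi_k(t)=w_k(z_0+r't,w_0)$ for $|t|<1$. We have $|\varphi_j-c(0)|\le C(\delta_j+\lambda^j)$, so $\varphi_j$ is thin. By Corollary 7, all $\varphi_k$ with $i\le k\le j$ are thin, uniformly in $k$.

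If $z_0=0$, Lemma 4 already gives a contradiction. Otherwise put $\zeta_0=p^i(z_0)$ and $r=r'|\zeta_0|/8$. Since $p^i$ is linear or a power,
$$B(\zeta_0,r)\subset p^i\bigl(B(z_0,r'/2)\bigr).$$
Fix $|\omega|<\delta_i$ and define $\xi_k$ as in Lemma 8. If $\zeta=p^i(z_0+r't)$ with $|t|<1/2$, Lemma 4 gives
$$|\xi_k(\zeta)-\varphi_{i+k}(t)|\le e^{-\gamma S}\qquad(0\le k\le j-i).$$
Hence the $\xi_k$ have exponentially small oscillation on $B(\zeta_0,r)$, and Lemma 8 applies with constants independent of $\omega$.

Consider
$$H(\zeta)=\xi_{j-i}(\zeta)-c(p^{j-i}(\zeta)).$$
By Lemma 8, it is holomorphic and bounded by $1$ on $B(\zeta_0,e^{\eta n}r)$. By Lemma 4, it is bounded by $\delta_i^3$ on $B(\zeta_0,r)$. Since $|\zeta_0|/r=8/r'=e^{o(n)}$, the three circles theorem gives
$$|H(0)|\le\delta_i^{3-o(1)}\le\delta_i^2 .$$
This holds for every $|\omega|<\delta_i$. So $f^{j-i}$ maps $B(c(0),\delta_i)$ into itself, which contradicts $c(0)\in J$. ∎

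### Bulging components

We need a quantitative form of Lilov's observation that the Fatou components of $f$ bulge.

**Lemma 10.** *Let $y$ lie in the Fatou set of $f$. For all large $k$, the disc $\{|z|\le\lambda^k\}\times\{f^k(y)\}$ lies in the Fatou set of $F$.*

*Proof.* This is clear if $y$ is attracted to an attracting cycle. Otherwise, by Sullivan's theorem and the classification of periodic components [Mil], the orbit of $y$ enters a rotation domain or a parabolic petal.

Replace $y$ by an iterate and change the coordinate $w$ if necessary. There is then a disc $B$ about $y$ on which all $f^k$ are univalent and uniformly bounded, with $|(f^k)'(y)|\ge k^{-3}$ for large $k$. This follows from the linearizing coordinate or the Fatou coordinate.

Put $B_k=(\frac12-\frac1k)B$. By Koebe's theorem, $f^{k+1}(B_{k+1})$ contains the $k^{-6}$-neighbourhood of $f^{k+1}(B_k)$ for large $k$. Hence the open sets
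$$W_k=\{|z|<2\lambda^k\}\times f^k(B_k)$$
satisfy $F(W_k)\subset W_{k+1}$ for large $k$. They are uniformly bounded, so they lie in the Fatou set of $F$. ∎

By backward invariance, every Fatou component of $f$ lies in a bulging component. By Sullivan's theorem, every bulging component is eventually mapped into a periodic one.

**End of the proof of Theorem A.** Let $U$ be a bidisc in a Fatou component of $F$. It suffices to show that some iterate of $U$ meets a bulging component.

Suppose that $w_k(U)\not\subset K_{1/4}$ for infinitely many $k$. Then the sets $F^k(U)$ accumulate at a point $(0,y)$ with $y\notin J$. This point lies in a bulging component, and we are done. Otherwise, since $F$ is open, we may replace $U$ by a bidisc in one of its images and assume that $w_k(U)\subset K_{1/4}$ for all $k\ge0$.

**Claim.** *Let $N$ be large, let $u\in\frac12U$, and let $\Delta$ be the bidisc of radius $N^{-2}$ about $u$. Then $w_N(4\Delta)$ contains every $y$ with $|y-w_N(u)|\le\Lambda\lambda^{N-1}$.*

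Suppose that such a $y$ is omitted. Then $\log(C/|w_N-y|)$ is positive and pluriharmonic on $4\Delta$. Harnack's inequality on complex lines through $u$ gives $|w_N-y|\le C\lambda^{N/3}$ on $2\Delta$. Hence $|\partial_ww_N|\le CN^2\lambda^{N/3}$ on $\Delta$, contrary to Theorem 9. This proves the claim.

Fix a large $N_0$. Take $u_{N_0}\in\frac14U$ and put $y=w_{N_0}(u_{N_0})$. We have $|w_{N+1}-f\circ w_N|\le\Lambda\lambda^N$ on $U$. So the claim gives, inductively, points $u_N$ with
$$w_N(u_N)=f^{N-N_0}(y),\qquad|u_{N+1}-u_N|\le4(N+1)^{-2}.$$
The corrections are summable, so these points stay in $\frac12U$.

It follows that the iterates of $f$ are bounded on the open set $w_{N_0}(\frac14U)$. Hence $y$ lies in the Fatou set of $f$. The first coordinate of $F^N(u_N)$ has modulus at most $\lambda^N$. By Lemma 10, for large $N$ the point $F^N(u_N)$ lies in the same Fatou component as $(0,f^{N-N_0}(y))$. This component is bulging, and Theorem A is proved. ∎

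**Proof of Corollary A.** Pass to an iterate that fixes a point of the attracting cycle. Since $q$ is monic, the map extends near that fibre to an attracting skew product, for which $\infty$ is superattracting in the invariant fibre. Some forward image of the given component meets this neighbourhood, so Theorem A applies. ∎

## Proof of Theorem B

We use the notation above for orbits of $f$. By (3) and Lemma 5, every orbit in $J$ that avoids the critical points satisfies
$$a_n\le2\kappa n+C_0\max_{k<n}\tau_k+C_\kappa\qquad\text{for every }\kappa>0.\tag{8}$$
So it suffices to prove that $\tau_n=o(n)$ almost everywhere on $J$. Fix $\varepsilon>0$ and a critical point $c\in J$, and put
$$E_n=\{w\in J:|f^n(w)-c|<e^{-\varepsilon n}\}.$$

We estimate the area of $E_n$ with Przytycki's shrinking neighbourhoods [Prz2]. Put $B_k=B(c,e^{-\varepsilon(n+k)/4})$. For $w\in E_n$ and $k\le n$, let $W_k$ and $W_k'$ be the components of $f^{-k}(B_k)$ and $f^{-k}(B_{k+1})$ that contain $f^{n-k}(w)$. Then $f(W_{k+1})=W_k'$ for $k<n$. Let $\eta<\varepsilon/8$ be given by Proposition 6 for $\varepsilon/8$.

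We claim that, for large $n$, $\operatorname{diam}W_k'\le e^{-\eta n/2}$ for all $k\le n$. This is clear for $k=0$. Suppose that it holds for the indices less than $k$. Then $W_k$ and its images up to time $k$ are small simply connected domains in $K_1$. By Lemma 1, the degree of $f^k:W_k\to B_k$ is bounded by a constant $d_*$ independent of $n$, $k$ and $w$.

The ratio of the radii of $B_{k+1}$ and $B_k$ is fixed. So $W_k'$ has bounded hyperbolic diameter in $W_k$, by the distortion lemma for proper maps of bounded degree [CJY]. By Koebe's theorem, $W_k$ contains a disc $4B$ such that $B$ has radius at least $\operatorname{diam}W_k'/C$. If this radius were at least $e^{-\eta n}$, Cauchy's inequality would give
$$\sup_B|(f^k)'|\le e^{\eta n-\varepsilon n/4}<e^{-\varepsilon n/8},$$
contrary to Proposition 6. Thus $\operatorname{diam}W_k'\le Ce^{-\eta n}$, and the claim follows.

In particular, $f^n:W_n\to B_n$ has degree at most $d_*$. So $W_n$ contains at most $d_*$ components $V$ of $f^{-n}(B(c,e^{-\varepsilon n}))$. Each is surrounded in $W_n$ by an annulus of modulus at least $\varepsilon n/(4\pi d_*)$. The modulus–area inequality gives
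$$\operatorname{area}V\le e^{-\varepsilon n/d_*}\operatorname{area}W_n.$$
Distinct domains $W_n$ are disjoint and lie in $K_1$. Hence $\operatorname{area}E_n\le Ce^{-\varepsilon n/d_*}$.

By the Borel–Cantelli lemma and (8), $\liminf\frac1n\log|(f^n)'(w)|\ge0$ for almost every $w\in J$. This is the first assertion.

By [LPS], a point of the Julia set of any polynomial that has positive upper Lyapunov exponent is not a Lebesgue density point of the Julia set. The second assertion follows. ∎
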